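\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dof}{dof}

\title{The number of realisations of a random graph in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d=d(n)$ be any dimension between $1$ and $n-2$. We prove that, asymptotically almost surely, the Erd\H{o}s--R\'enyi random graph process becomes $d$-rigid at the first step at which it has minimum degree at least $d$ and at least $dn-\binom{d+1}{2}$ edges. Once it has that minimum degree and at least one more edge than this count, its real and complex realisation numbers both equal $2^{n-t}$, where $t$ is the size of the $(d+1)$-core. This extends a theorem of Dewar, Nixon and Smith from fixed dimension to all dimensions. It also proves, in an exact form, the conjecture of Krivelevich, Lew and Michaeli on the rigidity of $G(n,p)$.
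\end{abstract}

\section{Introduction}

A \emph{realisation} of a graph $G$ in $\RR^d$ is a map $\p:V(G)\to\RR^d$. It is \emph{generic} if its coordinates are algebraically independent over $\mathbb Q$, and two realisations are \emph{equivalent} if they give every edge the same length. There are two standard ways to count equivalent realisations.
\begin{enumerate}
\item The \emph{real realisation number} $r_d(G)$ is the maximum, over generic $\p$, of the number of realisations equivalent to $\p$, counted up to isometries.
\item The \emph{complex realisation number} $c_d(G)$ is the corresponding count in $\mathbb C^d$, with squared length $\sum_i x_i^2$. It is the same for every generic $\p$.
\end{enumerate}
The graph is \emph{$d$-rigid} if these numbers are finite. It is \emph{globally $d$-rigid} if $r_d(G)=1$, which is equivalent to $c_d(G)=1$ \cite{GHT,GT}.

In the \emph{random graph process} one takes a uniformly random ordering $\omega$ of the edges of $K_n$, and $G(n,M,\omega)$ consists of the first $M$ of them. For fixed $d$, Lew, Nevo, Peled and Raz \cite{LNPR} showed that asymptotically almost surely (a.a.s.) the process becomes $d$-rigid when its minimum degree $\delta$ reaches $d$, and globally $d$-rigid when $\delta$ reaches $d+1$. Dewar, Nixon and Smith then found its realisation numbers. Their formula involves the \emph{$(d+1)$-core}, the largest subgraph of minimum degree at least $d+1$.

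\begin{theorem}[Dewar, Nixon and Smith \cite{DNS}]\label{thm:dns}
Fix $d$. A.a.s., every graph $G=G(n,M,\omega)$ with $\delta(G)\ge d$ satisfies $c_d(G)=r_d(G)=2^{n-t}$, where $t$ is the number of vertices in its $(d+1)$-core.
\end{theorem}

When $d$ grows with $n$ a second obstruction appears. A $d$-rigid graph needs at least
\[
M^*:=dn-\binom{d+1}{2}
\]
edges, and a globally $d$-rigid graph on $n\ge d+2$ vertices needs at least $M^*+1$ \cite{Hen}. This condition overtakes the degree condition near $d=\log n/(1-\log 2)$ \cite{PP}.

Krivelevich, Lew and Michaeli \cite{KLM1} extended the hitting time theorem for rigidity to $d\le c\log n/\log\log n$. They conjectured \cite[Conjecture 1.11]{KLM1} that $G(n,p)$ is a.a.s.\ rigid in dimension $(1-o(1))(1-\sqrt{1-p})n$ whenever $np/\log n\to\infty$; that is, that the edge count is asymptotically sharp. Peled and Peleg \cite{PP} proved this for $p=o(n^{-1/2})$. They also showed that $G(n,p)$ is a.a.s.\ rigid in dimension equal to its minimum degree when $np<(2-\eps)\log n/(1-\log2)$. For general $p$, the best results we know of are sharp up to a constant factor \cite{JLV,KLM2,KLM3}. In a different direction, Peled \cite{Peled} located the rigidity phase transition of $G(n,c/n)$ for fixed $d$.

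We show that the two obstructions are the only ones, in every dimension and down to a single edge.

\begin{theorem}\label{thm:main}
Let $d=d(n)$ be any integers with $1\le d\le n-2$. A.a.s.\ the following hold for every $0\le M\le\binom n2$, where $G=G(n,M,\omega)$ and $t$ is the number of vertices in the $(d+1)$-core of $G$.
\begin{enumerate}
\item $G$ is $d$-rigid if and only if $\delta(G)\ge d$ and $M\ge M^*$.
\item $G$ is globally $d$-rigid if and only if $\delta(G)\ge d+1$ and $M\ge M^*+1$.
\item If $\delta(G)\ge d$ and $M\ge M^*+1$, then the $(d+1)$-core is globally $d$-rigid, $n-t$ is the number of vertices of degree $d$, and
\[
c_d(G)=r_d(G)=2^{n-t}.
\]
\end{enumerate}
\end{theorem}

The conjecture follows with no error term.

\begin{corollary}\label{cor:klm}
Let $np/\log n\to\infty$ and let $M$ be the number of edges of $G=G(n,p)$. A.a.s.\ the largest $d\le n-1$ for which $G$ is $d$-rigid is
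\[
\Big\lfloor n-\tfrac12-\sqrt{(n-\tfrac12)^2-2M}\Big\rfloor=(1+o(1))\big(1-\sqrt{1-p}\big)n.
\]
\end{corollary}

Theorem~\ref{thm:main} leaves two questions open. At the single step $M=M^*$ it decides whether the realisation numbers are finite but does not evaluate them. (The formula is false at that step if $\delta(G)\ge d+1$, by (ii).) Also, the sequence $d(n)$ is chosen in advance: we do not show that one ordering works for all dimensions at once.

The proof builds on several earlier ideas. Finding a large clique in the rigidity closure and then enlarging it is the strategy of \cite{LNPR}, and our union bound over contracted matroids extends one in \cite{PP}. Special realisations built from vertex partitions are central to \cite{KLM1,KLM2,KLM3}. Lemma~\ref{lem:tensor} adapts the symmetry and sharp threshold argument by which Kudekar et al.\ \cite{KKMPSU} showed that Reed--Muller codes achieve capacity.

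\subsection{Random PSD matrix completion}

Let $B=P^\top P$, where $P$ is a generic real $(d+1)\times n$ matrix. Reveal the diagonal of $B$, and then its off-diagonal entries in the order $\omega$. A \emph{complex completion} is a matrix $Q^\top Q$, with $Q\in\mathbb C^{(d+1)\times n}$, that agrees with the revealed entries. For fixed rank, completions were counted in \cite{DNS}. We can allow any rank.

\begin{theorem}\label{thm:psd}
Let $1\le d=d(n)\le n-2$. A.a.s.\ the following holds for every $M$, with $G$ and $t$ as in Theorem~\ref{thm:main}. After $M$ steps there are finitely many complex completions if and only if $\delta(G)\ge d$ and $M\ge M^*$. If $\delta(G)\ge d$ and $M>M^*$, there are exactly $2^{n-t}$.
\end{theorem}

\subsection{Layout of paper}

Section~\ref{sec:prelim} collects background on random graphs, rigidity and stresses. Theorem~\ref{thm:main} and Corollary~\ref{cor:klm} are proved in Section~\ref{sec:proof}. Section~\ref{sec:psd} treats spheres and matrix completion, and Appendix~\ref{app} contains some routine random graph estimates.

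\section{Preliminaries}\label{sec:prelim}

\subsection{Random graph terminology}

We identify a graph with its edge set, so $|G|$ is its number of edges. Put $V=[n]$, $N=\binom n2$ and $w=n-d-1$, and note that $N-M^*=\binom{w+1}{2}$. We may pass to subsequences, so we assume that
\[
d/n\to\varrho\in[0,1]\qquad\text{and}\qquad d/\log n\to y\in[0,\infty].
\]
The case $w\le n^{1/5}$ is elementary and is handled in Section~\ref{sec:end}. Until then we assume $w>n^{1/5}$.

We study the process near a time $M_0$ supplied by the next lemma. Write $G_j=G(n,M_0+j,\omega)$, and let $e_j$ be the last edge of $G_j$.

\begin{lemma}\label{lem:random}
There are a constant $c>0$ and integers $M_0\ge M^*$, with $M_0=M^*$ if $y=\infty$ and $M_0=\Theta(n\log n)$ otherwise, for which the following hold a.a.s. Here $\Lambda=cM_0w/n^2\to\infty$, $L(G)$ is the set of vertices of degree at most $d+\Lambda$ in $G$, and $L=L(G_0)$.
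\begin{enumerate}
\item If $M_0>M^*$ then $\delta(G_0)<d$.
\item If $y=\infty$ then $L=\emptyset$. In all cases $|L|\le n^{0.3}$, any two vertices of $L$ are at distance at least $3$ in $G_0$, and no edge inside $L$ appears before the minimum degree has reached $d+1$.
\item For each fixed $\eta>0$ there is a constant $\gamma>0$ such that every set $B$ of at most $\gamma w$ vertices spans at most $\eta\Lambda|B|$ edges of $G_0$.
\item If $\varrho=1$ then the complement of $G_0$ has maximum degree $o(w)$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app}. Parts (ii) and (iii), with $\eta=1/4$, give a constant $\gamma_0>0$ such that a.a.s.\ $G_0$ has the following variant of the neighbourly property of \cite{DNS}:
\begin{equation}\label{eq:nbr}
\begin{minipage}{0.85\textwidth}
every nonempty $B\subseteq V\setminus L$ with $|B|\le\gamma_0w$ contains a vertex with at least $d+2$ neighbours in $V\setminus(L\cup B)$.
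\end{minipage}
\end{equation}

\subsection{Rigidity and realisation numbers}

The rows of the rigidity matrix of a generic realisation of $K_n$ define the \emph{$d$-rigidity matroid}, with rank function $\rk$ and closure $\cl$. The kernel of the rigidity matrix of $(G,\p)$ consists of its \emph{infinitesimal flexes}. A graph $F$ is \emph{closed} if $\cl(F)=F$. A \emph{bridge} of $G$ is an edge lying in no circuit of $G$. If $G$ has at least $d+1$ vertices, put
\[
\dof_d(G)=d|V(G)|-\binom{d+1}{2}-\rk(G).
\]
Then $G$ is $d$-rigid if and only if $\dof_d(G)=0$, that is, $\cl(G)$ is complete \cite{AR}. Every graph is $0$-rigid. We use the following known facts.

\begin{lemma}\label{lem:basic}
Let $G$ have at least $d+1$ vertices.
\begin{enumerate}
\item Every edge at a vertex of degree at most $d$ is a bridge. In a closed graph, a vertex with $d$ neighbours in a clique is adjacent to the whole clique.
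\item Adding a vertex of degree at least $d+1$ preserves global $d$-rigidity.
\item If $G$ is $(d+1)$-rigid then it is globally $d$-rigid \cite{Jor}.
\item If $G$ is $d$-rigid, then adding a vertex of degree $d$ doubles both $c_d$ and $r_d$ (see \cite{DG} and \cite[Section 2.2]{DNS}).
\end{enumerate}
\end{lemma}

Applying \eqref{eq:nbr} and Lemma~\ref{lem:basic}(i) to a maximal clique gives the next statement.

\begin{lemma}\label{lem:absorb}
Assume \eqref{eq:nbr}. If a closed graph $F$ contains all but at most one edge of $G_0$, and has a clique missing at most $\gamma_0w$ vertices, then $V\setminus L$ is a clique of $F$.
\end{lemma}

\subsection{Stresses and Gale duality}

A \emph{stress} of $(G,\p)$ is a symmetric matrix $\Omega$, indexed by $V(G)$, that is zero at all non-edges and whose kernel contains the all-ones vector and the $d$ coordinate vectors of $\p$. Stresses correspond to linear relations among the rows of the rigidity matrix. Let $\sigma(G)$ be the largest rank of a stress when $\p$ is generic. It does not depend on $\p$, and it is at most $|V(G)|-d-1$.

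\begin{theorem}\label{thm:stress}
Let $G$ have at least $d+2$ vertices.
\begin{enumerate}
\item If $\sigma(G)=|V(G)|-d-1$ then $G$ is globally $d$-rigid \cite{Con}.
\item If $G$ is globally $d$-rigid, then some generic realisation has a positive semidefinite stress of rank $|V(G)|-d-1$ \cite{CGT}.
\item If $\p$ is generic, then every coordinate vector of every infinitesimal flex lies in the kernel of every stress.
\end{enumerate}
\end{theorem}

For (iii), a flex at a generic $\p$ is tangent to a path of equivalent realisations \cite{AR}. These share all the stresses of $\p$ \cite{Con}, so one can differentiate along the path.

Given a graph $H$ and $x:V(H)\to\RR^k$, consider the products $x_ux_v\in\mathrm{Sym}^2\RR^k$ for $uv\in H$. An edge is \emph{$x$-dependent} if it has a nonzero coefficient in some linear relation among these products. We call $H$ \emph{$k$-free} if some such $x$ has no dependent edges. If $H$ is bipartite with parts $A,B$, we may instead use the tensors $x_u\otimes x_v$ with $u\in A$ and $v\in B$; we then add the words \emph{in the tensor sense}. A $k$-free bipartite graph is $k$-free in the tensor sense. The following duality is known (see \cite{BDGGZ}, and \cite{HMN} for rigidity of graphs with sparse complement).

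\begin{lemma}\label{lem:gale}
\begin{enumerate}
\item A graph on at least $d+1+k$ vertices with $k$-free complement is $d$-rigid.
\item Let $A,B$ be disjoint sets of at least $d+1+k$ vertices each in a closed graph $F$. If the non-edges between $A$ and $B$ form a graph that is $k$-free in the tensor sense, then there are no such non-edges.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{Gale transform} of a realisation on $u$ vertices is a $u\times(u-d-1)$ matrix $W$ whose columns form a basis of its affine dependencies. Independence of the products is a Zariski open condition. It survives appending coordinates and rescaling the vectors $x_v$. Any $u$ generic vectors in $\RR^{u-d-1}$ can be rescaled to sum to zero, and they are then the rows of a Gale transform.

Hence in (i) the products are independent when $x$ lists the rows of the Gale transform $W$ of a generic realisation. For each non-edge $f$ there is then a symmetric $Q$ such that $WQW^\top$ is nonzero at $f$ and zero at all other non-edges. This is a stress showing that $f$ lies in the closure. For (ii), use Gale transforms $W_A,W_B$ of the two parts and the stress with off-diagonal block $W_AQW_B^\top$, where $Q$ need not be symmetric.
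\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The argument has three stages.
\begin{enumerate}
\item We show that a closed graph containing the random graph either has few further edges or has an almost spanning clique (Proposition~\ref{prop:dichotomy}).
\item Circuits in the random graph are large. So if a circuit is likely to exist, then the last edge is likely to lie in the closure of the earlier ones, and the first alternative fails. This gives the exact time of rigidity (Proposition~\ref{prop:rigid}).
\item A minor of a stress of order at most $w$ has at most $w$ linear factors. This limits how often deleting a random edge can lower $\sigma$, and gives global rigidity one step later (Proposition~\ref{prop:global}).
\end{enumerate}

\subsection{Removing a few dependent edges}

\begin{lemma}\label{lem:few}
Suppose that at most $h$ edges of $H$ are $x$-dependent for some $x:V(H)\to\RR^k$. Then there is a set $T$ of at most $4\sqrt h$ vertices such that $H-T$ is $\lfloor k+20\sqrt h\rfloor$-free. The same holds in the tensor sense.

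In particular, if $H$ is the complement of $F$ and $|V(F)|\ge d+1+k+24\sqrt h$, then $F-T$ is $d$-rigid.
\end{lemma}

\begin{proof}
Let $R$ be the graph of $x$-dependent edges. If $x'$ witnesses that $R-T$ is $k'$-free, then the concatenation $(x,x')$ witnesses that $H-T$ is $(k+k')$-free. Indeed, projecting a relation to the first block of coordinates shows that it is supported on $R-T$, and projecting to the second shows that it is trivial. This also works in the tensor sense.

It therefore suffices to show that any graph $R$ with $h$ edges becomes $\lfloor20\sqrt h\rfloor$-free after deleting at most $4\sqrt h$ vertices. We use induction on $h$, the case $h=0$ being trivial. Delete the vertices of degree greater than $\sqrt h$; there are at most $2\sqrt h$ of them. Give each remaining vertex an independent, uniformly random standard basis vector of $\RR^a$, where $a=\lceil9\sqrt h\rceil\le10\sqrt h$. An edge is dependent only if another edge receives the same monomial. This has probability at most $2\sqrt h/a+2h/a^2<1/4$, so some assignment has at most $h/4$ dependent edges. By induction these become $\lfloor10\sqrt h\rfloor$-free after deleting at most $2\sqrt h$ more vertices, and concatenation completes the induction.

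The last assertion follows from Lemma~\ref{lem:gale}(i).
\end{proof}

\subsection{Random sets of tensors}

Let $\mathcal T_{s,k}$ be the matroid on $[s]^2$ represented by $x_i\otimes x'_j$, where the vectors $x_i,x'_j\in\RR^k$ are generic. For measurable $U:[0,1]^2\to[0,1]$, form $H_s(U)\subseteq[s]^2$ as follows: give each row and each column an independent uniform label in $[0,1]$, and include each pair independently with probability equal to the value of $U$ at its labels.

\begin{lemma}\label{lem:tensor}
Let $0<q<1$, and suppose that $U\le q$ and $\int U<q$. There is $0<\alpha<\sqrt q$ such that, in $\mathcal T_{s,\lfloor\alpha s\rfloor}$, the expected number of elements in circuits of $H_s(U)$ is $o(s^2)$ as $s\to\infty$.
\end{lemma}

\begin{proof}
In this proof, rank and nullity refer to $\mathcal T_{s,k}$.

\emph{A lower bound on rank.} Let $k=\alpha s$, and let $S\subseteq[s]^2$ have density $z$ and row densities $a_i$. Choosing $k$ rows and up to $k$ elements of $S$ in each gives an independent set. Averaging over the choice of rows,
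\[
\frac{\rk(S)}{s^2}\ge\frac\alpha s\sum_i\min(\alpha,a_i)\ge\alpha^2z+\alpha^2(1-\alpha)\,\frac1s\sum_ia_i(1-a_i).
\]
The same holds for the column densities. By the Efron--Stein inequality, the row and column averages of $a(1-a)$ sum to at least $z(1-z)$. Hence
\begin{equation}\label{eq:rank}
\rk(S)\ge z\,\psi_\alpha(z)\,s^2,\qquad\text{where }\psi_\alpha(z)=\alpha^2\big(1+\tfrac12(1-\alpha)(1-z)\big).
\end{equation}
We may assume that $u:=\int U$ is positive. The continuous function $\min(q,u/z)$ is strictly smaller than $\psi_{\sqrt q}(z)$ on $[0,1]$. So we can fix $\alpha<\sqrt q$ and $1<\theta_0<\theta<1/q$ with
\begin{equation}\label{eq:choice}
\theta\min(q,u/z)<\psi_\alpha(z)\qquad\text{for all }z\in[0,1].
\end{equation}
Take $k=\lfloor\alpha s\rfloor$. We claim that $H_s(\theta_0U)$ has expected nullity $o(s^2)$.

\emph{Step functions.} Suppose first that $U$ is constant on the cells of an $m\times m$ grid. At a cost of $o(s^2)$ in expected nullity, we may split the rows and columns deterministically into $m$ nearly equal classes. The pairs are then included independently. For a union $S$ of cells and $\tau\in[\theta_0,\theta]$, let $H(\tau,S)$ be the part of $H_s(\tau U)$ in $S$. For a cell $C$, let $f_{C,S}(\tau)$ be the probability that a given pair $e\in C$ is spanned by $H(\tau,S)-e$.

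This is an increasing event in independent bits whose biases are bounded away from $0$ and $1$ (cells where $U=0$ contribute no bits). Let $I_i$ be the probability that bit $i$ is pivotal. Talagrand's inequality \cite{Tal} (see \cite{CEL} for unequal biases) states that the probability $f$ of such an event satisfies
\[
f(1-f)=O\Big(\sum_i\frac{I_i}{\log(\mathrm e/I_i)}\Big).
\]
By symmetry under permutations of rows and columns, each value $I_i$ is shared by at least $s/m-2$ bits. So either $\sum I_i\ge\log s$, or every $I_i$ is $O(\log s/s)$. In both cases $\sum I_i=\Omega(f(1-f)\log s)$. Russo's formula gives $f'=\Omega(f(1-f)\log s)$, and so $\int_{\theta_0}^\theta f(1-f)\,d\tau\to0$. Thus we can choose $\tau=\tau(s)\in[\theta_0,\theta]$ at which $f_{C,S}(1-f_{C,S})\to0$ for all $C$ and $S$.

Suppose the claim fails. Pass to a subsequence on which it fails by a constant margin, each $f_{C,S}(\tau)$ tends to $0$ or $1$, and the expected nullity of each $H(\tau,S)$, divided by $s^2$, has a limit $g_S$. Choose $S$ minimal with $g_S>0$, and let $z>0$ be its measure. If $f_{C,S}\to0$ for a cell $C\subseteq S$, then in expectation only $o(s^2)$ elements of $C$ lie in circuits of $H(\tau,S)$. This gives $g_{S\setminus C}=g_S$, contrary to minimality. So $f_{C,S}\to1$ for every $C\subseteq S$, and in expectation $H(\tau,S)$ spans all but $o(s^2)$ pairs of $S$. Therefore
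\[
\rk(S)\le\EE|H(\tau,S)|+o(s^2)\le\theta\min(qz,u)s^2+o(s^2),
\]
which contradicts \eqref{eq:rank} and \eqref{eq:choice}.

\emph{General $U$.} Averaging $U$ over the cells of a fine grid preserves $u$ and the bound $q$, and changes $U$ arbitrarily little in $L^1$. The expected nullity changes by at most $\theta_0s^2$ times this $L^1$ distance, so the claim holds for $U$.

Finally, let $\nu(\tau)$ be the expected nullity of $H_s(\tau U)$. By Russo's formula, $\nu'(\tau)$ is the sum over $e$ of the probability that $e$ is spanned by $H_s(\tau U)-e$, weighted by the value of $U$ at $e$. So $\nu'$ is nondecreasing, and $\nu'(1)$ is the expected number of elements in circuits of $H_s(U)$. Hence $\nu'(1)\le\nu(\theta_0)/(\theta_0-1)=o(s^2)$.
\end{proof}

\subsection{Closed graphs that contain a random graph}

We use \emph{block assignments}. Given disjoint groups of vertices and an integer $k$, give each group its own summand $\RR^k$ in a direct sum. Assign generic vectors of that summand to the vertices of the group, and $0$ to any ungrouped vertices. Products belonging to different pairs of groups then lie in different summands. Between two distinct groups of size $s$ they represent $\mathcal T_{s,k}$.

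\begin{proposition}\label{prop:dichotomy}
Let $M\ge M^*$ with $M/n\to\infty$, and with $M=o(N)$ if $\varrho=0$. Let $\ell=o(M)$, with $\ell\le1$ if $\varrho=1$. Fix $\eps>0$. A.a.s.\ $G=G(n,M,\omega)$ has the following property. If $F$ is closed, $|G\setminus F|\le\ell$, and
\begin{equation}\label{eq:excess}
|F|\ge M^*+\eps(N-M^*)\qquad\text{or}\qquad M\ge(1+\eps)M^*,
\end{equation}
then $F$ has a clique missing at most $\eps w$ vertices.
\end{proposition}

\begin{proof}
Assume $\eps<1$, and let $H$ be the complement of $F$.

\medskip\noindent\emph{Case 1: $\varrho=1$.} Only the first alternative in \eqref{eq:excess} is possible, so $|H|\le(1-\eps)\binom{w+1}2$. By Lemma~\ref{lem:random}(iv), $H$ has maximum degree $\Delta=o(w)$. Fix a large integer $s$ and put $a=\lfloor(1-\eps/4)w/s\rfloor$. Place the vertices independently and uniformly into $a$ groups, and use a block assignment with summands $\RR^s$.

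Consider $uv\in H$. With probability $1-o(1)$ its ends lie in different groups; condition on these two groups. Let $Y$ count the other edges of $H$ between them. Then
\[
\EE Y\le2|H|/a^2+2\Delta/a\le(1-\eps/2)s^2.
\]
The expected number of pairs of adjacent edges between the two groups is $O(\Delta/a+|H|\Delta/a^3)=o(1)$. It follows that $\operatorname{Var}Y\le\EE Y+o(1)$. By Chebyshev's inequality, with probability at least $1-4/(\eps s)^2-o(1)$ the edges between the two groups form a matching of size at most $s^2$. The tensors of such a matching are independent, since they can be specialised to distinct basis tensors.

So some assignment in dimension at most $(1-\eps/4)w$ has at most $h=5w^2/(\eps s)^2$ dependent edges. For large $s$ we have $24\sqrt h\le\eps w/4$. Lemma~\ref{lem:few} then gives $T$ with $|T|\le\eps w$ and $F-T$ rigid. As $F$ is closed, $F-T$ is complete.

\medskip\noindent\emph{Case 2: $0<\varrho<1$.} Put $q=(1-\varrho)^2$, the limit of $(N-M^*)/N$. By Chernoff's bound, a.a.s.\ $G$ has at most $q|A||B|+o(n^2)$ non-adjacent pairs in $A\times B$, uniformly over all $A,B\subseteq V$. Suppose that the conclusion fails for a sequence of graphs $G$ with this property.

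Pass to a subsequence along which $H$ converges to a graphon $U$ (see \cite{Lov}). Then $U\le q$ almost everywhere, and either alternative in \eqref{eq:excess} gives $\int U<q$. Take $\alpha<1-\varrho$ from Lemma~\ref{lem:tensor}. Fix a small $\gamma>0$, and then $s$ for which the expectation in that lemma is at most $\gamma s^2/2$.

Split $V$ at random into groups of size $s$, leaving fewer than $s$ vertices over. The part of $H$ between two given groups converges in distribution to $H_s(U)$. Only $O(n)$ edges lie inside groups or meet leftover vertices. Hence some block assignment with summands $\RR^{\lfloor\alpha s\rfloor}$ has dimension at most $\alpha n$ and at most $\gamma n^2$ dependent edges. If $\gamma$ is small, then $n\ge d+1+\alpha n+24\sqrt\gamma\,n$ and $4\sqrt\gamma\,n\le\eps w$. Lemma~\ref{lem:few} now gives the required clique, a contradiction.

\medskip\noindent\emph{Case 3: $\varrho=0$.} Fix $\eta>0$, small in terms of $\eps$. We first find a structured subgraph that covers most of $F$.

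Apply Lemma~\ref{lem:tensor} with $U\equiv1-\eta$ and $q=1-\eta/2$ to get $\alpha<1$. Choose $\gamma>0$ with $24\sqrt\gamma\le\min(\eta,(1-\alpha)/2)$, and $s$ for which the expectation in that lemma is at most $\gamma s^2/4$. Let $(A,B)$ be a $\zeta$-regular pair in $F$ of density at least $\eta$, with $|A|=|B|=a=\Omega(n)$. If $\zeta\le\eta$ is small enough, the counting lemma shows that the part of $H$ between random $s$-subsets of $A$ and $B$ is within total variation distance $\gamma/4$ of $H_s(U')$, for a constant $U'\le1-\eta$.

Split $A$ and $B$ at random into groups of size $s$, and use a block assignment on each side, both in the same space of dimension at most $\alpha a$. For some splitting, at most $\gamma a^2$ edges of $H$ between $A$ and $B$ are dependent in the tensor sense. Since $d=o(a)$, Lemmas~\ref{lem:few} and~\ref{lem:gale}(ii) give a set $T$ with $|T|\le\eta a$ such that $F$ contains every pair between $A\setminus T$ and $B\setminus T$.

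Now apply Szemer\'edi's regularity lemma to $F$, with at least $1/\eta$ parts, and treat each regular pair of density at least $\eta$ in this way. We obtain $S\subseteq F$ with $|F\setminus S|\le4\eta n^2$, where $S$ is a union of $O(1)$ complete bipartite graphs with parts of size $\Omega(n)$. All constants depend only on $\eta$, so there are $\mathrm e^{O(n)}$ possibilities for $S$. Write $|S|=zN$.

The graph $S$ has at least $\sqrt z(n-1)$ non-isolated vertices, each of degree $\Omega(n)$. In a random vertex order, each has at least $d$ earlier neighbours with probability $1-o(1)$. Keeping $d$ backward edges at every such vertex gives an independent set (an argument also used in \cite{Vil}). Hence
\begin{equation}\label{eq:S}
\rk(S)\ge(\sqrt z-o(1))M^*.
\end{equation}

Let $g_1,\dots,g_M$ be the edges of $G$ in order. Fix a possible $S$ and a set $R\subseteq[M]$ with $|R|\le\ell$, and put
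\[
F_i=\cl\big(S\cup\{g_j:j<i,\ j\notin R\}\big).
\]
Call $i$ \emph{idle} if $|F_i\setminus S|\le4\eta n^2$ and $g_i\in F_i$. Given the past, $i$ is idle with probability at most $(|S|+4\eta n^2)/(N-M)\le z+9\eta$. By Azuma's inequality, there are more than $(z+10\eta)M$ idle indices with probability at most $\exp(-\eta^2M/2)$. There are only $\mathrm e^{o(M)}$ pairs $(S,R)$, so a.a.s.\ this happens for none of them.

Given $F$, take $S$ as above and $R=\{i:g_i\notin F\}$. Every $F_i$ lies in $F$, so each non-idle $i\notin R$ increases the rank. With \eqref{eq:S} this gives
\[
M^*\ge\rk(F)\ge(\sqrt z-o(1))M^*+(1-z-11\eta)M.
\]
Suppose that $1-z\ge\sqrt\eta$. Rearranging and dividing by $1-\sqrt z$ gives
\[
(1+\sqrt z)(1-11\sqrt\eta)M\le(1+o(1))M^*.
\]
Then $M\le(1+O(\sqrt\eta))M^*$ and $z=O(\eta)$, with absolute implied constants, so $|F|=O(\eta N)$. This contradicts \eqref{eq:excess}. Hence $|H|\le\sqrt\eta\,n^2$, and Lemma~\ref{lem:few} with $k=0$ gives the clique.
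\end{proof}

\subsection{The exact time of rigidity}

\begin{proposition}\label{prop:rigid}
A.a.s.\ $V\setminus L$ is a clique of $\cl(G_0)$.
\end{proposition}

\begin{proof}
If $G_0$ is independent, then $M_0=M^*$ and $G_0$ is rigid. We claim that there is a constant $c'>0$ such that a.a.s., if $G_0$ is dependent, then at least $c'M_0$ of its edges lie in circuits.

If $M_0\ge2M^*$, then at least $M_0-M^*\ge M_0/2$ edges do. A circuit has minimum degree at least $d+1$, so if $\varrho>0$ it has at least $\binom{d+2}2=\Omega(n^2)$ edges. In the remaining case $\Lambda=O(d)$, and Lemma~\ref{lem:random}(iii) shows that a circuit has $\Omega(n)$ vertices. It therefore has $\Omega(dn)=\Omega(M_0)$ edges. This proves the claim.

Fix $0<\eps\le\gamma_0$. Let $\mathcal B$ be the event that at least $c'M_0$ edges of $G_0$ lie in circuits and $|\cl(G_0)|<M^*+\eps(N-M^*)$. Given $G_0$, the edge $e_0$ is uniform among its edges. If $e_0$ lies in a circuit, then $e_0\in\cl(G_{-1})=\cl(G_0)$. On the other hand, given $G_{-1}$, the edge $e_0$ is uniform among its non-edges. Hence
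\[
c'\,\PP[\mathcal B]\le\PP\Big[e_0\in\cl(G_{-1})\text{ and }|\cl(G_{-1})|<M^*+\eps(N-M^*)\Big]\le\frac{\eps(N-M^*)+1}{N-M_0+1}=\eps+o(1).
\]
Outside $\mathcal B$ and an event of probability $o(1)$, either $G_0$ is rigid or Proposition~\ref{prop:dichotomy} and Lemma~\ref{lem:absorb} apply to $\cl(G_0)$. Since $\eps$ is arbitrary, the result follows.
\end{proof}

\subsection{Three lemmas on the rank of a stress}

The first lemma bounds the effect of deleting an edge.

\begin{lemma}\label{lem:delete}
Let $E'\subseteq G$, and for $g\in E'$ let $b(g)$ be the number of bridges of $G-g$ in $E'$. Then
\[
\sum_{g\in E'}\frac{\sigma(G)-\sigma(G-g)}{1+b(g)}\le\sigma(G).
\]
\end{lemma}

\begin{proof}
Fix a generic realisation, and let $\mathcal S$ be the space of stresses of $G$. Bridges of $G$ contribute nothing to the sum. For any other edge $g$, the stresses of $G-g$ form a hyperplane of $\mathcal S$. If $g'\neq g$ gives the same hyperplane, then $g'$ is a bridge of $G-g$. So it suffices to bound the sum of $\sigma(G)-\sigma(G-g)$ over the distinct hyperplanes.

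Choose a minor of order $\sigma(G)$ that is not identically zero on $\mathcal S$. It is a polynomial of degree $\sigma(G)$. It vanishes to order at least $\sigma(G)-\sigma(G-g)$ along the hyperplane of $g$, so it is divisible by that power of the corresponding linear form. Comparing degrees proves the bound.
\end{proof}

The second concerns adding edges. It is close in spirit to the linked pair arguments of \cite{Gar,JV}.

\begin{lemma}\label{lem:add}
Let $X$ be $d$-rigid with at least $d+2$ vertices. Form $X^+$ by adding every pair $f$ with $\sigma(X+f)=\sigma(X)$. If $X^+$ is globally $d$-rigid, then $\sigma(X)=|V(X)|-d-1$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:stress}(ii), choose a generic $\p$ at which $X^+$ has a positive semidefinite stress $\Omega^+$ with kernel of dimension $d+1$. Let $\Omega$ be a stress of $(X,\p)$ of rank $\sigma(X)$, and let $v\in\ker\Omega$.

If $\Omega$ has maximum rank in a linear space of symmetric matrices, then $v^\top\Omega'v=0$ for every $\Omega'$ in that space. To see this, expand the Schur complement of $\Omega+\tau\Omega'$ to first order in $\tau$. This applies to the stresses of $X$, and to those of $X+f$ for each added pair $f$. Since $X$ is rigid, these span the stresses of $X^+$. Thus $v^\top\Omega^+v=0$, and so $v\in\ker\Omega^+$. Hence $\dim\ker\Omega\le d+1$.
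\end{proof}

The third shows that a graph with a stress of large rank has few flexes, provided that it is rigid in a slightly lower dimension.

\begin{lemma}\label{lem:flex}
Suppose that $\sigma(Z)=|V(Z)|-d-1-m>0$ and that $Z$ is $d'$-rigid, where $0\le d'\le d$. Then $\dof_d(Z)\le(d-d')(m+1)$.
\end{lemma}

\begin{proof}
Let $\p^1,\dots,\p^d$ be the coordinate vectors of a generic realisation. For $1\le i\le d$, let $Y_i$ be the space of first coordinate vectors of infinitesimal flexes of $(\p^1,\dots,\p^i)$. The flexes with first coordinate zero are those of a generic realisation in dimension $i-1$. Therefore
\[
\dim Y_i=i+\dof_i(Z)-\dof_{i-1}(Z).
\]
By Theorem~\ref{thm:stress}(iii), $\dim Y_d\le d+1+m<|V(Z)|$.

For $i<d$, appending a zero coordinate gives $Y_i\subseteq Y_{i+1}$, and an infinitesimal rotation gives $\p^{i+1}\in Y_{i+1}$. But $Y_i$ is a proper subspace defined over $\mathbb Q(\p^1,\dots,\p^i)$, so $\p^{i+1}\notin Y_i$. Thus the dimensions strictly increase, and $\dim Y_i\le i+1+m$ for all $i\le d$. Sum over $d'<i\le d$.
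\end{proof}

\subsection{Global rigidity of the core}

Let $C\supseteq V\setminus L$ be the set of vertices of degree at least $d+1$ in $G_0$, and put $X_j=G_j[C]$.

\begin{proposition}\label{prop:global}
A.a.s.\ $X_1$ is globally $d$-rigid.
\end{proposition}

\begin{proof}
Let $b_j$ be the number of bridges of $G_j$ with no end in $L$. Put $\sigma_j=\sigma(G_j)$ and $m_j=|C|-d-1-\sigma_j$. We only consider $j\le\log n$.

By Lemma~\ref{lem:random}(ii), a.a.s.\ none of these edges $e_j$ with $j\ge1$ meets $L$. In that case $L(G_j)=L$. Moreover, for any pair $f\subseteq C$, every circuit of $G_j+f$ lies inside $C$. So $\sigma(X_j)=\sigma_j$ and $\sigma(X_j+f)=\sigma(G_j+f)$. By Proposition~\ref{prop:rigid} and Lemma~\ref{lem:random}(ii), a.a.s.\ $C$ is a clique of $\cl(G_0)$, and hence every $X_j$ is $d$-rigid. By Theorem~\ref{thm:stress}(i), it suffices to show that $m_1=0$ a.a.s.

Apply Lemma~\ref{lem:delete} to $G_{j+1}$, with $E'$ the set of edges that avoid $L(G_{j+1})$. Let $\xi_j\ge0$ be the summand belonging to $e_{j+1}$, or $0$ if $e_{j+1}\notin E'$. Given $G_{j+1}$, its last edge is uniform among its edges. Therefore
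\begin{equation}\label{eq:xi}
\EE\xi_j\le w/M_0=O(1/\log n),
\end{equation}
and a.a.s.\ $\sigma_{j+1}-\sigma_j=\xi_j(1+b_j)$ for all $j$ in our range.

\begin{claim}\label{cl:decay}
There is $J=o(\log n)$ such that a.a.s.\ $b_J=0$ and $b_j\le2^{1-j}b_1$ for all $1\le j\le J$.
\end{claim}

\begin{proof}
Proposition~\ref{prop:dichotomy}, with $M=M_0$ and $\ell=1$, holds for every fixed $\eps$ and hence for some sequence $\eps_n\to0$. Condition on a graph $G_0$ satisfying this, together with \eqref{eq:nbr}, the bound on $|L|$ and the conclusion of Proposition~\ref{prop:rigid}.

Let $g$ be a bridge counted by $b_j$, where $j\ge1$, and put $F=\cl(G_j-g)$. Since $g\notin F$, Lemma~\ref{lem:absorb} and Proposition~\ref{prop:dichotomy} give $|F|<M^*+\eps_n(N-M^*)$. Thus $e_{j+1}\in F$ with conditional probability at most $2\eps_n$. If $e_{j+1}$ avoids $L$, then it lies in $\cl(G_j)$ and is not a bridge of $G_{j+1}$. If also $e_{j+1}\notin F$, then it creates a circuit through $g$.

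Hence $\EE[b_{j+1}\mid G_j]\le\theta b_j$, where $\theta=2\eps_n+O(n^{-0.7})\to0$. By Markov's inequality, $b_j>2^{1-j}b_1$ has probability at most $(2\theta)^{j-1}$ for $j\ge2$, and these bounds sum to $o(1)$. Taking $J=2+\lfloor3\log n/\log(1/\theta)\rfloor$ gives $\EE b_J\le n^2\theta^{J-1}\le1/n$.
\end{proof}

\begin{claim}\label{cl:end}
A.a.s.\ $m_J=0$.
\end{claim}

\begin{proof}
Fix $\gamma>0$, small in terms of $\gamma_0$. Suppose that $X_J^+$, as defined in Lemma~\ref{lem:add}, has at most $\gamma^2w^2$ non-edges. Apply Lemma~\ref{lem:few} with $k=0$ in dimension $d+1$. It gives $T$ with $|T|\le\gamma_0w$ such that $X_J^+-T$ is $(d+1)$-rigid, and hence globally $d$-rigid. Using Lemma~\ref{lem:basic}(ii), we restore the vertices of $T\setminus L$ one at a time by \eqref{eq:nbr}. We then restore those of $T\cap L$, whose neighbours in $G_0$ all lie outside $L$. So $X_J^+$ is globally $d$-rigid, and $m_J=0$ by Lemma~\ref{lem:add}.

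The graph $G_J$ has at most $w^2$ non-edges. It follows that
\[
\PP[\sigma_{J+1}>\sigma_J]\ge\gamma^2\,\PP[m_J>0]-o(1).
\]
Since $b_J=0$ a.a.s., the left side is at most $\PP[\xi_J\ge1]+o(1)$, which is $o(1)$ by \eqref{eq:xi}.
\end{proof}

\begin{claim}\label{cl:bridges}
For every fixed $\eps>0$, a.a.s.\ $b_1\le\eps(m_1+1)M_0/w$.
\end{claim}

\begin{proof}
Let $Z$ be the union of the circuits of $G_1$, with no isolated vertices. It is nonempty because $|G_1|>M^*$. It has minimum degree at least $d+1$, and $V(Z)\subseteq C$. Put
\[
m=|V(Z)|-d-1-\sigma_1,\qquad k=\dof_d(Z),\qquad B=V\setminus(V(Z)\cup L).
\]
Then $m\ge0$ and $m+|B|\le m_1$. The bridges counted by $b_1$ lie inside $V(Z)\cup B$, and each adds one to the rank of $Z$. Hence
\begin{equation}\label{eq:b}
b_1\le k+d|B|.
\end{equation}
Lemma~\ref{lem:flex} with $d'=0$ gives $b_1\le d(m_1+1)$. This suffices if $\varrho=1$ or $y=0$, since then $dw=o(M_0)$. So assume that $\varrho<1$ and $y>0$. Now $d$, $\Lambda$ and $M_0/w$ all have the same order.

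By Proposition~\ref{prop:rigid}, $e_1$ is a bridge of $G_1$ with probability $o(1)$. Since $e_1$ is a uniform edge of $G_1$, there is a sequence $\ell=o(M_0)$ such that a.a.s.\ $|G_1\setminus Z|\le\ell$. Every edge meeting $B$ is a bridge, so $|B|=o(n)$. Lemma~\ref{lem:random}(ii) and (iii) then give
\[
b_1\ge(d+\Lambda-1-\Lambda/4)|B|\ge(d+\Lambda/2)|B|.
\]
Together with \eqref{eq:b}, this yields $|B|\le2k/\Lambda$ and so $b_1=O(k)$.

Fix a small $\eta>0$ and put $d'=d-\lceil\eta d\rceil$. The ratio of $M_0$ to $d'n-\binom{d'+1}2$ is at least a constant greater than $1$. So Proposition~\ref{prop:dichotomy}, applied in dimension $d'$, shows that the $d'$-dimensional closure of $Z$ has a clique $A\subseteq V(Z)$ with $n-o(n)$ vertices. Take $A$ maximal. If $V(Z)\setminus A$ is nonempty, then by Lemma~\ref{lem:random}(iii) one of its vertices has at most $\eta d$ neighbours in $V(Z)\setminus A$. That vertex has at least $d'$ neighbours in $A$ in the graph $Z$, contradicting maximality.

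Thus $Z$ is $d'$-rigid, and Lemma~\ref{lem:flex} gives $k\le\lceil\eta d\rceil(m_1+1)$. The constant in $b_1=O(k)$ does not depend on $\eta$, so the claim follows.
\end{proof}

By Claims~\ref{cl:decay} and~\ref{cl:end}, a.a.s.
\[
m_1=\sum_{j=1}^{J-1}(\sigma_{j+1}-\sigma_j)\le\sum_{j=1}^{J-1}\xi_j+b_1\sum_{j=1}^{J-1}2^{1-j}\xi_j.
\]
We apply \eqref{eq:xi} and Markov's inequality to the two sums on the right. The first is a.a.s.\ at most $1/4$, because $J=o(\log n)$. The second is at most $w/(4\eps M_0)$ with probability at least $1-8\eps$. By Claim~\ref{cl:bridges}, with probability at least $1-8\eps-o(1)$ we get $m_1\le\frac14+\frac14(m_1+1)$, which forces $m_1=0$. Since $\eps$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Completing the proof}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The conditions in (i) and (ii) are necessary for every graph, as recalled in the introduction.

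Suppose first that $w\le n^{1/5}$. The complement of $G(n,M^*,\omega)$ has $\binom{w+1}2=o(\sqrt n)$ edges, so a.a.s.\ it is a matching. Let $z_1,\dots,z_w$ be the standard basis of $\RR^w$. We can assign vectors so that the edges of the matching receive the distinct monomials $z_az_b$. By Lemma~\ref{lem:gale}(i), the graph is $d$-rigid.

One step later, assign the products $z_az_b$ ($a<b$) and $(z_1-z_a)(z_1+z_a)$ ($a>1$) to the remaining non-edges. These are independent, and the symmetric matrix $Q$ annihilating them, which is unique up to scale, is nonsingular. This condition is open and invariant under rescaling. As in Lemma~\ref{lem:gale}, it therefore holds for the Gale transform $W$ of a generic realisation. The stress $WQW^\top$ has rank $w$, so $G(n,M^*+1,\omega)$ is globally $d$-rigid. So are all later graphs, and the theorem follows in this case.

Now let $w>n^{1/5}$, and let $G=G(n,M,\omega)$ satisfy $\delta(G)\ge d$ and $M\ge M^*$. By Lemma~\ref{lem:random}(i), either $M=M_0=M^*$ or $M>M_0$. In the first case $G$ is $d$-rigid by Proposition~\ref{prop:rigid}, since each vertex of $L$ has at least $d$ neighbours in $V\setminus L$.

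Suppose that $M>M_0$. Global rigidity persists when edges are added, so we need only consider times up to the first $M>M_0$ at which $\delta(G)\ge d+1$. By Lemma~\ref{lem:random}(ii), at these times each vertex outside $C$ has all its neighbours in $V\setminus L$. So the vertices of degree at least $d+1$ induce a graph obtained from $X_1$ by adding edges and vertices of degree at least $d+1$. By Proposition~\ref{prop:global} and Lemma~\ref{lem:basic}(ii), this graph is globally $d$-rigid. In particular it is the $(d+1)$-core. Each of the other $n-t$ vertices is joined to it by exactly $d$ edges. Lemma~\ref{lem:basic}(iv) now gives $c_d(G)=r_d(G)=2^{n-t}$, and (i)--(iii) follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:klm}]
A.a.s.\ $M=(1+o(1))pN$. Conditioning on $M$, it suffices to treat $G(n,M,\omega)$ for an arbitrary sequence with $M/(n\log n)\to\infty$. The displayed integer $d$ is the largest $d\le n-1$ with $M^*\le M$, so no larger dimension is possible. If $d=n-1$ the graph is complete. Otherwise $d/\log n\to\infty$, and a.a.s.\ $\delta(G(n,M^*,\omega))\ge d$. This follows from Lemma~\ref{lem:random}(ii), or from the matching argument above when $w\le n^{1/5}$. Now apply Theorem~\ref{thm:main}(i).
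\end{proof}

\section{PSD matrix completion and spherical realisation numbers}\label{sec:psd}

Let $c_d^*(G)$ and $r_d^*(G)$ be the complex and real realisation numbers of $G$ on the $d$-sphere. Let $G*o$ be the \emph{cone} of $G$, obtained by joining a new vertex to every vertex. Then $c_d^*(G)=c_{d+1}(G*o)$ \cite{DG} and $r_d^*(G)=r_{d+1}(G*o)$ \cite[Proposition 4.2]{DNS}.

\begin{corollary}\label{cor:sphere}
Theorem~\ref{thm:main} also holds for realisations on the $d$-sphere, with $c_d^*$ and $r_d^*$ in place of $c_d$ and $r_d$.
\end{corollary}

\begin{proof}
A graph is $d$-rigid if and only if its cone is $(d+1)$-rigid \cite{Whi}, and the same is true for global rigidity \cite{CW}. This gives (i) and (ii). In (iii), the cone of the core is globally $(d+1)$-rigid, and $G*o$ is obtained from it by adding $n-t$ vertices of degree $d+1$. Apply Lemma~\ref{lem:basic}(iv) in dimension $d+1$.
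\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:psd}]
By \cite[Proposition 4.4]{DNS}, the number of complex completions after $M$ steps is $c_d^*(G(n,M,\omega))$. Corollary~\ref{cor:sphere} gives the result.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:random}}\label{app}

Write $D=2M_0/n$ for the average degree of $G_0$. Each vertex degree is hypergeometric, so Chernoff's bounds apply.

\emph{Parts (i), (ii) and (iv) when $y=\infty$.} Take $M_0=M^*$ and $c=1/2$, so that (i) is vacuous. We have $D-d=dw/n\ge Dw/(2n)=2\Lambda$. If $\varrho<1$, then $\Lambda=\Theta(D)$ and $D/\log n\to\infty$. A.a.s.\ all degrees are then $(1+o(1))D$, so $L=\emptyset$. If $\varrho=1$, the complement of $G_0$ has average degree $w(w+1)/n=o(w)$. Since $w>n^{1/5}$, a.a.s.\ its maximum degree is $o(w)$, which is (iv). All degrees of $G_0$ are then $d+w-o(w)$, while $\Lambda\sim w/4$. So again $L=\emptyset$.

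\emph{Parts (i) and (ii) when $y<\infty$.} For $0\le z\le x$ put $\varphi(x,z)=x-z+z\log(z/x)$. Suppose that a uniformly random graph has average degree $(x+o(1))\log n$, and that $0\le k=(z+o(1))\log n$ with $z<x$. By Stirling's formula, a given vertex has degree at most $k$ with probability $n^{-\varphi(x,z)+o(1)}$.

Choose $x_0>y$ with $\varphi(x_0,y)=0.9$, and put
\[
M_0=\max\big\{M^*,\lceil\tfrac12x_0n\log n\rceil\big\}.
\]
At time $\lceil\frac12x_0n\log n\rceil$, the expected number of vertices of degree less than $d$ is $n^{0.1+o(1)}$. The standard second moment argument \cite[Chapter 3]{Bol} shows that a.a.s.\ there is one. This proves (i).

Now $D/\log n\to x:=\max(2y,x_0)$, and $\varphi(x,y)\ge0.9$. Choose $c>0$ so small that $y+cx/2<x$ and $\varphi(x,y+cx/2)>0.8$. A given vertex then lies in $L$ with probability at most $n^{-0.8}$, so a.a.s.\ $|L|\le n^{0.3}$.

The expected number of paths of length $1$ or $2$ in $G_0$ is $n^{1+o(1)}$. Given such a path, both its ends lie in $L$ with probability at most $n^{-1.6+o(1)}$. So a.a.s.\ no such path joins two vertices of $L$. The probability that one of the next $n\log^2n$ edges lies inside $L$ is $O(|L|^2\log^2n/n)=o(1)$. By that time the minimum degree a.a.s.\ exceeds $d$, since $d=O(\log n)$. This proves (ii).

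\emph{Part (iii).} If $\varrho=1$, then $\Lambda\sim w/4$, and the trivial bound $|B|^2/2$ suffices. Otherwise $\eta\Lambda\ge\eta'D$ for a constant $\eta'>0$. The expected number of $b$-sets spanning at least $\eta'Db$ edges is at most
\[
\left[\frac{\mathrm en}{b}\Big(\frac{\mathrm eb}{\eta'n}\Big)^{\eta'D}\right]^b.
\]
Since $D\to\infty$, the sum of these bounds over $1\le b\le\eta'n/\mathrm e^2$ tends to $0$. \qed

\end{document}
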